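\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defini}[theorem]{Definition}
\newtheorem*{assumptions}{Assumptions}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Localization for supercritical quantum percolation]
{Pure point spectrum for supercritical quantum percolation on trees and tree-strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
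Quantum percolation asks for the spectral type of the adjacency operator of a percolation cluster.
On trees and tree-strips of finite cone type we prove exponential and dynamical localization at all energies
slightly above the critical point, so the quantum percolation threshold is strictly larger than the classical one.
The same holds for the local limit of the Erd\H{o}s--R\'enyi graph with mean degree slightly above one.
The proof uses no Wegner estimate, and it also gives localization at large disorder on tree-strips for
arbitrary bounded single-site laws with small atoms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\TT$ be an infinite rooted tree and $\GG$ a connected graph with $m<\infty$ vertices. The product graph
$\TT\times\GG$ is a tree-strip of width $m$; for $m=1$ it is the tree itself. Keeping each edge independently with
probability $p$ produces a random subgraph, which has an infinite cluster when $p$ exceeds the critical value $p_c$.
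Quantum percolation is the study of the adjacency operator of this subgraph. For $p<p_c$ its spectrum is trivially
pure point. The \emph{quantum percolation threshold} $p_q\geq p_c$ is the infimum of those $p$ for which continuous
spectrum occurs with positive probability. In the same way one defines a threshold $c_q\geq 1$ for the Poisson
Galton--Watson tree of mean $c$, the local limit of the Erd\H{o}s--R\'enyi graph $G(M,c/M)$.

The model goes back to de Gennes, Lafore and Millot \cite{GLM} and to Kirkpatrick and Eggarter \cite{KE}. The basic
prediction is that an infinite cluster need not carry a quantum particle, so that there is an Anderson transition
strictly inside the supercritical phase. On trees this was argued by Harris \cite{Ha}, and for the
Erd\H{o}s--R\'enyi graph one expects $c_q\approx 1.42$, see \cite{BG}.

The delocalized half of this picture has been proved on trees. Absolutely continuous (a.c.) spectrum for weak random
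potentials was found by Klein on the Bethe lattice \cite{Kl}, by Keller, Lenz and Warzel on trees of finite cone
type \cite{KLW}, and by Klein and Sadel on the corresponding strips \cite{KS,Sa}. For random geometry it was found by
Keller \cite{Ke}, by Bordenave, who showed $p_q<1$ on regular trees \cite{Bo}, and by Arras and Bordenave, who showed
$c_q<\infty$ \cite{AB}.

The localized half has remained open. The known results on localization and mobility edges on trees
\cite{AM,Ai,AW,AL,DrS} use fractional moments, and so need a regular single-site distribution. The
recent preprints on $\ZZ^d$ \cite{O1,O2} also concern a potential with a density. Singular laws have been treated in
one dimension \cite{CKM}, on radial trees \cite{DFS}, and on $\ZZ^d$ by multi-scale methods that depend on
polynomial volume growth \cite{BK,DS,Im,LLZ}. Percolation has a further difficulty. Finitely supported
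eigenfunctions give the density of states a dense set of atoms \cite{CC,Sal}, so a Wegner estimate is false. For the
Erd\H{o}s--R\'enyi graph, localization is known near the spectral edges when the degree diverges \cite{ADK}. To our
knowledge, not even the absence of a.c.\ spectrum was known for any $c>1$, or on a regular tree for any $p>p_c$.

In this article we prove $p_q>p_c$ on all tree-strips of finite cone type that satisfy two standard assumptions, and
we prove $c_q>1$. Instead of estimating a resolvent we count. An eigenfunction that is large at two distant
vertices almost determines a positive fraction of the disorder between them, and so few configurations can have one.
Varying a set of free sites while the rest is fixed is an idea of Bourgain and Kenig \cite{BK}, and sites whose
influences on an eigenvalue have separated sizes are used by Imbrie \cite{Im}. The new point is a comparison of two
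configurations through their Wronskian. It involves only ratios of amplitudes, and so it is not affected by exact or
nearly exact degeneracies.

\vspace{.2cm}

We now describe the models. The generation of a vertex $x$ of $\TT$ or $\TT\times\GG$ is denoted by $|x|$, with $|x|=0$ at
the root. The \emph{cone} of $y\in\TT$ consists of $y$ and its descendants. A tree of finite cone type is
given by a matrix $S\in\ZZ_+^{s\times s}$: each vertex carries a label in $\{1,\dots,s\}$, and a vertex with label $i$ has
$S_{ij}$ children with label $j$. We use the following two conditions from \cite{Sa}.

\begin{assumptions}
\noindent\begin{enumerate}
\item[{\rm (S1)}] Every vertex has at least two children.
\item[{\rm (S2)}] Every vertex has proper descendants of every label.
\end{enumerate}
\end{assumptions}

Both hold for a rooted regular tree with branching number at least two. They imply $0<p_c\leq\frac12$.
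We consider three random operators $H$.
\begin{enumerate}
\item[(A)] $H$ is the adjacency operator of a Galton--Watson tree with offspring law $(\pi_k)_{k\geq0}$ and finite
mean $c$. It is essentially self-adjoint by Lemma~\ref{lem-sa}.
\item[(B)] $H$ is the adjacency operator of bond percolation with parameter $p$ on $\TT\times\GG$, where $\TT$ is of
finite cone type.
\item[(C)] $H=\Delta+\lambda V$, where $\Delta$ is the adjacency operator of $\TT\times\GG$ and the $V(x)$ are
independent with a common compactly supported law $\nu$.
\end{enumerate}
The eigenfunction correlator is
\begin{equation}
Q(v,x):=\sup\big\{\,|\langle v|f(H)|x\rangle|\;:\;f\text{ Borel},\ |f|\leq 1\,\big\}.
\end{equation}

\begin{defini}\label{def-loc}
$H$ is \emph{localized with rate} $\gamma>0$ if almost surely every vertex $v$ has a radius $r_v<\infty$ such that
\begin{equation}\label{eq-loc}
\sum_{|x|\geq n}Q(v,x)\leq e^{-\gamma n}\qquad\text{for all } n\geq r_v,
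\end{equation}
and if $\PP(r_v>n)\leq Ce^{-\gamma n}$ for $|v|=0$.
\end{defini}

This implies that the whole spectrum is pure point, that there is an orthonormal basis of exponentially decaying
eigenfunctions, and that $e^{-itH}|v\rangle$ has exponential tails uniformly in time (see Section~\ref{sec-proofs}).

\begin{theorem}\label{main-A}
For every $\sigma>0$ there are $\ve,\gamma>0$ such that model {\rm (A)} is localized with rate $\gamma$ whenever
$\pi_0,\pi_1,\pi_2\geq\sigma$ and $c\leq1+\ve$. In particular, $c_q>1$.
\end{theorem}

\begin{theorem}\label{main-B}
Assume {\rm (S1)} and {\rm (S2)}, and let $\GG$ be any finite connected graph. There are $\ve,\gamma>0$ such that model
{\rm (B)} is localized with rate $\gamma$ for $p_c\leq p\leq p_c+\ve$. In particular, $p_q>p_c$.
\end{theorem}

\begin{theorem}\label{main-C}
For all $K\geq2$ and $m\geq1$ there is $\delta>0$ with the following property. If every vertex of $\TT$ has at most $K$
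children and every atom of $\nu$ has mass less than $\delta$, then model {\rm (C)} is localized with rate $\log K$ for all
large $\lambda$.
\end{theorem}

For finite graphs we obtain the following. For $c>1$ a positive fraction of the vertices lies in the giant
component, so the statement is not only about the small components.

\begin{coro}\label{cor-ER}
There is $\gamma>0$ such that for every $a>0$ and all $c>1$ sufficiently close to $1$, the adjacency matrix $A$ of
$G(M,c/M)$ and a fixed vertex $o$ satisfy
\begin{equation}
\limsup_{M\to\infty}\;\E\sup_{|t|\leq M^a}\ \sum_{x:\,\dist(o,x)\geq n}\big|\langle x|e^{-itA}|o\rangle\big|^2
\leq Ce^{-\gamma n}\qquad\text{for all } n.
\end{equation}
\end{coro}

\begin{remark}
\noindent\begin{enumerate}[{\rm (i)}]
\item Together with \cite{AB,Bo} we get $1<c_q<\infty$, and $p_c<p_q<1$ on regular trees. Thus the predicted transition
exists. We do not show that there is only one transition, and our $\ve$ is extremely small.
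\item For $c>1$ the expected spectral measure of the Poisson tree has a continuous part \cite{BSV}. Finitely
supported eigenfunctions have algebraic eigenvalues, so they cannot exhaust the basis given by Theorem~\ref{main-A}.
The theorem therefore describes genuine Anderson localization on the infinite tree.
\item The weak disorder results \cite{Kl,KS,Sa} allow singular potentials. Theorem~\ref{main-C} supplies the localized
phase for all bounded laws without large atoms, including discrete ones. It does not cover two-valued potentials.
\item The proofs use cuts of bounded size, and they say nothing about $\ZZ^d$ for $d\geq2$.
\end{enumerate}
\end{remark}

All three theorems come from one finite-volume estimate. Let $H_R$ be the restriction of $H$ to the generations $\leq R$.
A real eigenvector is called \emph{indecomposable} if it is not the sum of two eigenvectors with disjoint supports. Such
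a vector is supported in a single cluster. Two vertices $v,x$ are \emph{$\tau$-linked} if some normalized
indecomposable eigenvector $\psi$ satisfies $|\psi(v)|\geq\tau$ and $|\psi(x)|\geq\tau$. We write $v\leftrightarrow x$ if $v$ and
$x$ are in the same cluster.

\begin{theorem}\label{main2}
The constants in Theorems~\ref{main-A}, \ref{main-B} and \ref{main-C} can be chosen so that, under the respective
hypotheses, for every vertex $v$ there is $C<\infty$ such that for all $R\geq n>|v|$
\begin{align}
\E\,\#\{x:\ |x|=n,\ v\leftrightarrow x\}&\leq Ce^{\gamma n},\label{eq-vol}\\
\E\,\#\{x:\ |x|=n,\ v\text{ and }x\text{ are $e^{-6\gamma n}$-linked for }H_R\}&\leq Ce^{-\gamma n}.\label{eq-link}
\end{align}
In model {\rm (A)} the expectation is conditional on the generations up to $|v|$, and $C$ may depend on them.
\end{theorem}

Section~\ref{sec-growth} bounds the growth of slightly supercritical clusters. Section~\ref{sec-count} contains the
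counting estimate, which is the core of the paper. In Section~\ref{sec-gates} we construct finite subgraphs, called
gates, to which this estimate applies. In Section~\ref{sec-ray} we find many gates along a ray and obtain
Theorem~\ref{main2}. The main theorems are deduced in Section~\ref{sec-proofs}. Two elementary facts are proved in the
appendix.

\section{Cluster growth near the critical point}\label{sec-growth}

This section concerns model (B) under (S1) and (S2). For $y\in\TT$ let $F_y=\{y\}\times\GG$ be its fibre. If $w$ is a
descendant of $y$, we write $y\Rightarrow w$ for the event that an open path over the cone of $y$ joins $F_y$ to $F_w$. Let
$S_n(y)$ be the set of descendants of $y$ at distance $n$.

We use two standard inequalities for product measures \cite[Chapter~2]{Gr}. The Harris inequality says that increasing
events are positively correlated. The BK inequality says that the probability that two connections occur along
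edge-disjoint open paths is at most the product of their probabilities.

\begin{lemma}\label{lem-growth}
For every $\gamma>0$ there are $\ve>0$ and $C<\infty$ such that for $p\leq p_c+\ve$ and all $y$ and $n$,
\[
\sum_{w\in S_n(y)}\PP_p(y\Rightarrow w)\leq Ce^{\gamma n}.
\]
\end{lemma}

\begin{proof}
By monotonicity it suffices to treat $p=p_c+\ve$. All parameters in the proof lie in $[p_c/2,3/4]$, and $c_0,C_0$
denote positive constants depending only on $S$ and $\GG$. Let $a_p(y,w)$ be the probability that $y\Rightarrow w$ by a path that stays
in the generations $\leq|w|$. We first show
\begin{equation}\label{eq-a}
\sum_{w\in S_n(y)}a_{p_c}(y,w)\leq C_0\qquad\text{for all } y \text{ and } n\geq1.
\end{equation}
By (S2), each $w\in S_n(y)$ has a descendant $w'$ within distance $s$ that carries the label of $y$. Call $w'$ an offspring
of $y$ if the event defining $a_p(y,w)$ occurs and all edges of the strip over the segment $[w,w']$ are open. The edges
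inside $F_y$ play no role here. Iterating the definition therefore uses disjoint sets of edges and gives a
Galton--Watson process. By the Harris inequality its mean is at least $c_0\sum_w a_p(y,w)$. Its survival produces an infinite
cluster, so this mean is at most $1$ for $p<p_c$. Since $a_p$ is a polynomial in $p$, \eqref{eq-a} follows.

Now let $y=y_0,\dots,y_n=w$ be the path to some $w\in S_n(y)$. For $j<n$, the side graph of $y_j$ is the strip over the cone
of $y_j$ with the cone of $y_{j+1}$ removed. Let $\xi_j$ record the partition of $F_{y_j}$ into open clusters of the side graph,
together with the states of the $m$ edges from $F_{y_j}$ to $F_{y_{j+1}}$. The $\xi_j$ are independent. The event $y\Rightarrow w$ is an
increasing function of them, if coarser partitions count as larger. Define $\xi^r_j$ in the same way, using only the part
of the side graph within $r$ generations of $y_j$.

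If $\xi_j\neq\xi_j^r$, some self-avoiding open path between two points of $F_{y_j}$ descends by more than $r$ generations.
Then there are $z\in S_r(y_j)$ and two edge-disjoint open paths from $F_{y_j}$ to $F_z$, one of which stays in the generations
$\leq|z|$. The other needs an open edge above each of $r$ edges of $\TT$. By the BK inequality,
\[
\PP_p(\xi_j\neq\xi^r_j)\leq(1-4^{-m})^r\sum_{z\in S_r(y_j)}a_p(y_j,z).
\]
Given $\eta>0$, choose $r$ large and then $\ve$ small. By \eqref{eq-a} and continuity in $p$, the law of $\xi_j$ at $p_c+\ve$ is
within total variation distance $\eta$ of the law of $\xi^r_j$ at $p_c$. This is uniform, as there are only finitely many
types of side graphs. The maximal value of $\xi_j^r$ has probability at least $c_0$. So for each increasing event, the first law gives at
most $1+\eta/c_0$ times the probability given by the second. Replacing the $\xi_j$ one at a time, we get
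\begin{align*}
\PP_{p_c+\ve}(y\Rightarrow w)&\leq(1+\eta/c_0)^n\,\PP_{p_c}(y\Rightarrow w\text{ within the generations}\leq|w|+r)\\
&\leq C_r\,(1+\eta/c_0)^n\,a_{p_c}(y,w''),
\end{align*}
where $w''$ is any element of $S_r(w)$. The last step is the Harris inequality, applied with the event that the strip
over $[w,w'']$ is open. Sum over $w$, use \eqref{eq-a}, and take $\eta$ with $1+\eta/c_0\leq e^\gamma$.
\end{proof}

\section{The counting estimate}\label{sec-count}

Let $H$ be the adjacency operator of a finite graph plus a real potential. Suppose the vertices are partitioned into
$\Lambda_0,\dots,\Lambda_N$, and that every edge lies within one part or joins two consecutive parts. The edges between
$\Lambda_{j-1}$ and $\Lambda_j$ form the \emph{$j$-th cut}. We assume that they are pairwise disjoint and that there are at most
$m$ of them. For a function $\psi$, let $t_j(\psi)$ be its $\ell^2$ norm on the endpoints of the $j$-th cut.

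Let $U_1,\dots,U_N$ be disjoint non-empty sets of at most $d$ vertices each, with $U_j\subset\Lambda_{j-1}\cup\Lambda_j$. Their
elements are the \emph{control vertices}. Each control vertex $u$ has a list of $q$ \emph{loads}. A load is one of the following.
\begin{itemize}
\item A real number added to the potential at $u$. Its self-energy $\Sigma(E)$ is this number.
\item A finite rooted tree $Y$ whose root $\rho$ is joined to $u$ by an edge. Its self-energy is the rational function
$\Sigma(E)=\langle\rho|(E-A_Y)^{-1}|\rho\rangle$, where $A_Y$ is the adjacency matrix of $Y$.
\end{itemize}
We write $\Sigma_{u,a}$ for the self-energy of the $a$-th load at $u$. A choice $\alpha=(\alpha_u)$ of one load for each control
vertex defines an operator $H_\alpha$. An attached tree is counted in the part that contains its control vertex.

If $H_\alpha\psi=E\psi$ and $Y$ is attached at $u$, then $(E-A_Y)\psi|_Y=\psi(u)|\rho\rangle$. Projecting on the cyclic subspace of
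$|\rho\rangle$ shows that
\begin{equation}\label{eq-load}
\psi(\rho)=\Sigma(E)\psi(u)\ \text{ if $E$ is not a pole of $\Sigma$},\qquad\psi(u)=0\ \text{ if it is.}
\end{equation}
Away from poles, a load of either kind therefore adds the term $\Sigma(E)\psi(u)$ to the eigenvalue equation at $u$.

Let $I\subset\RR$ and $\beta:I\to[0,1]$. We need two properties.
\begin{enumerate}
\item[(G1)] If $H_\alpha\psi=E\psi$ with $E\in I$, then $t_j(\psi)\leq\beta(E)\max_{u\in U_j}|\psi(u)|$ for all $j$.
\item[(G2)] If $E,E'\in I$ satisfy $\beta(E)\beta(E')>0$ and $|E-E'|\leq\beta(E)\beta(E')$, then all $\Sigma_{u,a}$ are finite at
$E$ and $E'$, and
\[
|\Sigma_{u,a}(E)-\Sigma_{u,a'}(E')|>3\beta(E)\beta(E')\qquad\text{for } a\neq a'.
\]
\end{enumerate}
The first says that an eigenfunction is small at each cut, relative to a nearby control vertex. The second says that
different loads can be told apart at this precision. Nothing is assumed about the rest of the graph.

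\begin{prop}\label{prop-count}
Assume {\rm (G1)} and {\rm (G2)}. Let $v\in\Lambda_0$ and $x\in\Lambda_N$ be vertices of the original graph, and let
$0<\tau\leq1$. The fraction of choices $\alpha$ for which $v$ and $x$ are $\tau$-linked by an eigenvector of $H_\alpha$ with eigenvalue
in $I$ is at most
\begin{equation}\label{eq-count}
C_m\,q^{1/4}\,\tau^{-4m}\,\vartheta^N,\qquad\text{where}\quad\vartheta=2(d+1)q^{-1/4}
\end{equation}
and $C_m$ depends only on $m$.
\end{prop}

\begin{proof}
For $N\leq1$ the bound is trivial, so let $N\geq2$. For each $\alpha$ in question fix a linking eigenvector $\psi$ with eigenvalue
$E$, and write $t_j=t_j(\psi)$. If some $t_j$ were zero, the restrictions of $\psi$ to the two sides of the $j$-th cut would be
non-zero eigenvectors. Hence $t_j>0$ for all $j$.

\emph{Step 1: the signature of $\alpha$.} Let $i$ be an index for which $t_i$ is minimal. For $j\neq i$ choose $w_j\in U_j$
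maximizing $|\psi|$, so that
\begin{equation}\label{eq-tj}
0<t_i\leq t_j\leq\beta(E)\,|\psi(w_j)|\leq\beta(E).
\end{equation}
Sort the indices $j\neq i$ into four classes, according to whether $j<i$ or $j>i$, and whether $w_j\in\Lambda_{j-1}$ or
$w_j\in\Lambda_j$. Let $J$ be a largest class and $F=\{w_j:j\in J\}$. Then $|F|\geq(N-1)/4$, and $F$ lies on one side of the $i$-th
cut. Let $\Lambda^*$ be the other side. It contains one of the vertices $v,x$, which we call $z$. We fix the sign of $\psi$ so that
$\psi(z)\geq\tau$.

The values of $\psi/t_i$ on the endpoints of the $i$-th cut form a unit vector $\zeta\in\RR^{2m}$, padded with zeros if
necessary. Partition the unit sphere of $\RR^{2m}$, once and for all, into at most $C_m\tau^{-(4m-2)}$ cells of diameter at most
$\tau^2/2$. The \emph{signature} of $\alpha$ consists of $i$, $F$ and the cell that contains $\zeta$. There are at most
$C_mN(d+1)^N\tau^{-(4m-2)}$ signatures.

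We claim that at most $2\tau^{-2}$ choices $\alpha$ have a given signature and given loads outside $F$. The fraction of
choices with a given signature is then at most $2\tau^{-2}q^{-(N-1)/4}$. Since $N\leq2^N$, this proves \eqref{eq-count}.

\emph{Step 2: two choices with almost the same energy.} Suppose that $k>2\tau^{-2}$ choices share a signature and the loads
outside $F$. Their operators agree on $\Lambda^*$. The restrictions of the $k$ eigenvectors to $\Lambda^*$ have norm at most $1$, and
their sum is at least $k\tau$ at $z$. Expanding the squared norm of this sum shows that two of them, say $\psi$ and $\psi'$,
satisfy
\begin{equation}\label{eq-overlap}
\langle\psi,\psi'\rangle_{\Lambda^*}\geq\tau^2-1/k>\tau^2/2.
\end{equation}
Primes refer to the second choice, and we abbreviate $\beta=\beta(E)$, $\beta'=\beta(E')$. Define the Wronskian of the $j$-th cut by
\[
W_j=\sum\big(\psi(y_-)\psi'(y_+)-\psi(y_+)\psi'(y_-)\big),
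\]
where the sum runs over its edges $\{y_-,y_+\}$ with $y_-\in\Lambda_{j-1}$. By Cauchy--Schwarz, $|W_j|\leq t_jt_j'$. As the Wronskian is
antisymmetric, we also have $|W_i|\leq t_it_i'\,|\zeta-\zeta'|\leq t_it'_i\tau^2/2$.

Multiply the eigenvalue equation of $\psi$ by $\psi'$ and that of $\psi'$ by $\psi$, subtract, and sum over $\Lambda^*$. This gives
$(E-E')\langle\psi,\psi'\rangle_{\Lambda^*}=\pm W_i$. With \eqref{eq-overlap} and \eqref{eq-tj} we obtain
\begin{equation}\label{eq-EE}
|E-E'|\leq t_it_i'\leq\beta\beta'.
\end{equation}
Since $t_it_i'>0$, property (G2) applies.

\emph{Step 3: the dominant difference.} Let $J'\subset J$ be the non-empty set of those $j$ for which the two loads at $w_j$
differ. Put
\[
s=\max_{j\in J'}|\psi(w_j)\psi'(w_j)|,
\]
and let $w$ be a vertex where this maximum is attained. By \eqref{eq-tj} we have $s>0$ and $t_jt_j'\leq\beta\beta's$ for all
$j\in J'\cup\{i\}$. Hence
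\begin{equation}\label{eq-small}
|E-E'|\leq\beta\beta's,\qquad|W_j|\leq\beta\beta's\quad\text{for } j\in J'\cup\{i\}.
\end{equation}
The cuts with indices in $J'\cup\{i\}$ divide the graph into unions of consecutive parts. By the choice of $J$, either each
$w_j$, $j\in J'$, lies in the union directly before the $j$-th cut, or each lies in the union directly after it. So no union
contains two of these vertices. Let $\Lambda$ be the union that contains $w$, without any tree attached at $w$. On $\Lambda$ the two
eigenvalue equations differ only through the energy and the load at $w$. The summation used in Step~2 now gives
\[
(E-E')\langle\psi,\psi'\rangle_\Lambda=\big(\Sigma_{w,\alpha_w}(E)-\Sigma_{w,\alpha'_w}(E')\big)\psi(w)\psi'(w)+B,
\]
where $B$ is a signed sum of at most two Wronskians $W_j$ with $j\in J'\cup\{i\}$. By (G2), the first term on the right has
modulus greater than $3\beta\beta's$. By \eqref{eq-small}, the left side has modulus at most $\beta\beta's$, and
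$|B|\leq2\beta\beta's$. This contradiction proves the claim.
\end{proof}

\section{Construction of gates}\label{sec-gates}

In models (A) and (B) there is no potential, so (G1) and (G2) have to be produced by geometry. Let $Y_k$ be the full
binary tree with $k$ generations, and let $Y_0$ be empty. Fix $q=12^4$, so that $\vartheta=\frac12$ when $d=2$.

A \emph{gate of type $(k,\ell)$} is a path $u,y_1,\dots,y_{2\ell},u'$ in which each $y_j$ carries a copy of $Y_k$ and has no
further neighbours. Its cut is the middle edge $\{y_\ell,y_{\ell+1}\}$. Its control vertices are $u$ and $u'$, with the loads
$Y_1,\dots,Y_q$. These two vertices may be connected to the rest of the graph.

\begin{lemma}\label{lem-gate}
The real line is covered by finitely many sets $I$, each with a type $(k,\ell)$ and a function $\beta:I\to[0,1]$, such that
gates of this type satisfy {\rm (G1)} and {\rm (G2)} on $I$ in any ambient graph.
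\end{lemma}

\begin{proof}
The self-energies of the $Y_k$ satisfy $\Sigma_0=0$ and $\Sigma_{k+1}=(E-2\Sigma_k)^{-1}$. Thus $\Sigma_k=P_{k-1}/P_k$, where
$P_{-1}=0$, $P_0=1$ and $P_{k+1}=EP_k-2P_{k-1}$. Consecutive polynomials have no common zero. Induction on $j$ gives
\[
\Sigma_k-\Sigma_j=\frac{2^jP_{k-j-1}}{P_jP_k}\qquad(0\leq j<k).
\]
Let $\Zz$ be the finite set of zeros of $P_1\cdots P_q$. On $\RR\setminus\Zz$ the values $\Sigma_1,\dots,\Sigma_q$ are finite and pairwise
distinct. For $a\leq q$, the function $\Sigma_a$ is the Stieltjes transform, up to sign, of a probability measure on $\Zz$. Hence
\begin{equation}\label{eq-lip}
|\Sigma_a(E)-\Sigma_a(E')|\leq\frac{|E-E'|}{\dist(E,\Zz)\dist(E',\Zz)}.
\end{equation}

Fix $E_0\in\RR\cup\{\infty\}$. We choose $k$ so that the function
\[
b(E):=2\,|E-\Sigma_k(E)|^{-1}
\]
satisfies $b(E_0)<1$, and $b(E_0)=0$ if $E_0\in\Zz\cup\{\infty\}$. There are three cases.
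\begin{itemize}
\item If $E_0\in\Zz$, take $k$ with $P_k(E_0)=0$.
\item If $E_0\notin\Zz$ and $2<|E_0|\leq\infty$, take $k=0$.
\item If $E_0\notin\Zz$ and $|E_0|\leq2$, write $E_0=2\sqrt2\cos\theta$, so that $|\sin\theta|\geq1/\sqrt2$. Then
\[
|\Sigma_k(E_0)|=\frac{|\sin k\theta|}{\sqrt2\,|\sin(k+1)\theta|}.
\]
By Dirichlet's approximation theorem the denominator can be made arbitrarily small, and then the numerator is close to
$|\sin\theta|$. Take $k$ with $4<|\Sigma_k(E_0)|\leq\infty$.
\end{itemize}

Let $I$ be the real part of a small neighbourhood of $E_0$ in $\RR\cup\{\infty\}$ on which $b\leq b_0<1$, and whose closure meets
$\Zz\cup\{\infty\}$ at most in $E_0$. There is an integer $\mu\geq1$ such that for all $E\in I$ with $b(E)>0$,
\begin{equation}\label{eq-sep}
\dist(E,\Zz)\geq b(E)^\mu,\qquad|\Sigma_a(E)-\Sigma_{a'}(E)|\geq b(E)^\mu\quad(1\leq a<a'\leq q).
\end{equation}
Indeed, the left sides are bounded below away from $E_0$. They can tend to zero at $E_0$ only if $E_0\in\Zz\cup\{\infty\}$, and then only
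to finite order, while $b$ vanishes there. Constant factors are absorbed by increasing $\mu$, because $b\leq b_0<1$.
Choose $\ell$ so large that
\[
\beta:=2b^\ell\leq\tfrac13b^{2\mu}\quad\text{on } I.
\]

Let $\psi$ be an eigenfunction with eigenvalue $E\in I$, and put $y_0=u$, $y_{2\ell+1}=u'$. By \eqref{eq-load}, either $b(E)=0$ and
$\psi(y_j)=0$ for $1\leq j\leq2\ell$, or
\[
(E-\Sigma_k(E))\,\psi(y_j)=\psi(y_{j-1})+\psi(y_{j+1})\qquad(1\leq j\leq2\ell).
\]
In both cases $|\psi(y_j)|\leq b(E)\max\{|\psi(y_{j-1})|,|\psi(y_{j+1})|\}$. So the maximum of $|\psi|$ along the path is attained at $u$ or $u'$.
By iteration, $|\psi(y_\ell)|$ and $|\psi(y_{\ell+1})|$ are at most $b(E)^\ell$ times this maximum. This proves (G1).

Let $E,E'$ be as in (G2), and write $b=b(E)>0$, $b'=b(E')>0$. By \eqref{eq-lip} and \eqref{eq-sep},
\[
|\Sigma_a(E)-\Sigma_{a'}(E')|\geq b^\mu-\frac{\beta(E)\beta(E')}{(bb')^\mu}\geq\tfrac89b^\mu>3\beta(E)\beta(E').
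\]
This proves (G2). Finitely many of the sets $I$ cover $\RR$, because $\RR\cup\{\infty\}$ is compact.
\end{proof}

\section{Gates along a ray}\label{sec-ray}

We now prove Theorem~\ref{main2}. Fix $v$ and $R\geq n>|v|$, and put $\tau=e^{-6\gamma n}$. A vertex $x$ of generation $n$ lies over a
vertex $w$ of the tree. Let $y$ be the ancestor of $w$ in generation $|v|$. There are finitely many possible $y$, so we fix one.
We call the path from $y$ to $w$ the ray.

\subsection*{Models (A) and (B)}
It suffices to treat eigenvalues in one set $I$ from Lemma~\ref{lem-gate}, and to take the smallest of the resulting
constants $\kappa$ below. Let $(k,\ell)$ be the type that belongs to $I$, and put $h=\max\{k,q\}$ and $L=2\ell+4$. On the ray, choose disjoint
segments of $L$ consecutive vertices whose generations lie strictly between $|v|$ and $n-h-1$. We call them blocks. There
is room for at least $n/L-C$ blocks.

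In each model we will specify $q^2$ \emph{gate configurations} of a block, one for each pair of loads. In these
configurations the $2\ell+2$ inner vertices of the block carry a gate. Different blocks will be independent, and each
gate configuration will have probability at least $\rho/q^2$ for some $\rho\in(0,1)$. We can therefore generate the blocks
as follows. Each block is \emph{marked} independently with probability $\rho$. A marked block receives a uniformly chosen
gate configuration, and an unmarked block is drawn from the remaining law. The number $N$ of marked blocks satisfies
\begin{equation}\label{eq-N}
\E\,2^{-N}\leq(1-\rho/2)^{n/L-C}\leq Ce^{-\kappa n},
\end{equation}
where $\kappa>0$ depends only on $\rho$ and $L$.

Condition on everything except the loads in the marked blocks. The middle edges of these blocks are consecutive cuts
between $v$ and $x$, each consisting of one edge. No gate is affected by the truncation at generation $R$.
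Proposition~\ref{prop-count}, with $m=1$, $d=2$ and $\vartheta=\frac12$, bounds the conditional probability of a $\tau$-link with
eigenvalue in $I$ by
\begin{equation}\label{eq-cond}
C\tau^{-4}2^{-N}=Ce^{24\gamma n}2^{-N}.
\end{equation}
We take $\gamma=\kappa/26$.

\emph{Model} (A). We may assume $c\leq2$. We use the size-biased tree of \cite{LPP}. It represents the expectation of
a sum over the descendants $x$ of $y$ in generation $n$ as $c^{\,n-|v|}$ times an expectation for a tree with a distinguished ray.
In that tree the ray vertices before $x$ have independent numbers of children with law $(j\pi_j/c)_{j\geq1}$. All children off
the ray, and $x$ itself, are roots of independent Galton--Watson trees.

The forests hanging off the ray are thus independent and identically distributed. Such a forest is empty with
probability $\pi_1/c\geq\sigma/2$. It consists of a single $Y_j$, $j\geq1$, with probability at least $\sigma^{2^j}$. A gate configuration
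prescribes the forests at the inner vertices of a block. So $\rho$, $\kappa$ and $\gamma$ depend only on $\sigma$. Choose $\ve\leq1$ with
$1+\ve\leq e^\gamma$. Then \eqref{eq-vol} holds. By \eqref{eq-N} and \eqref{eq-cond}, the expected number of linked vertices is at most
\[
Ce^{\gamma n}e^{24\gamma n}e^{-26\gamma n}=Ce^{-\gamma n}.
\]

\emph{Model} (B). Let $p_c\leq p\leq\frac34$. To a block we assign all edges of the strip over the subtree formed by the
block and by the descendants that branch off the ray at its vertices, down to depth $h+1$. These sets of edges are
disjoint and of bounded size. Fix one layer $\TT\times\{g\}$. In a gate configuration the following edges are open, and all other
edges of the block are closed:
\begin{itemize}
\item all edges inside the first and the last fibre of the block,
\item the edges of the layer along the block,
\item the edges of the layer that form and attach the binary trees of the gate.
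\end{itemize}
These trees can be embedded by (S1). The constants $\rho$, $\kappa$ and $\gamma$ then depend only on $S$ and $\GG$. Changing a load
changes the graph as in Section~\ref{sec-count}, up to isolated vertices, on which a linking eigenvector vanishes.

A link requires $v\leftrightarrow x$, and hence $y\Rightarrow w$. This event is preserved when the configuration of a block is replaced by any
gate configuration. Indeed, a connecting path uses no edge of the block before its first visit to the first fibre or
after its last visit to the last fibre. A gate configuration connects all points of these two fibres. So the event
$y\Rightarrow w$ does not depend on the loads, and it is increasing in the marks. (This is the mechanism of Kesten's pattern
theorem \cite{Kes}.) By \eqref{eq-cond}, the Harris inequality for the marks, and \eqref{eq-N},
\[
\PP(v,x\text{ are $\tau$-linked with eigenvalue in } I)\leq Ce^{24\gamma n}\,\E\big(1_{\{y\Rightarrow w\}}2^{-N}\big)
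\leq Ce^{-2\gamma n}\,\PP(y\Rightarrow w).
\]
Now choose $\ve\leq\frac14$ from Lemma~\ref{lem-growth} for this $\gamma$. Summing over $x$ gives both \eqref{eq-vol} and \eqref{eq-link}.

\subsection*{Model (C)}
Take $\gamma=\log K$, so that \eqref{eq-vol} holds. All degrees are at most $D=K+m$. Put $d=2mD$, and choose $q$ so large that
\begin{equation}\label{eq-q}
(\vartheta+2m/q)^{1/4}\leq e^{-(24m+2)\gamma}.
\end{equation}
Let $\delta=1/q$. If all atoms of $\nu$ have mass less than $\delta$, then for large $\lambda$ every closed interval of length $8mD+2$ has
probability less than $1/q$ under the law of $\lambda V(x)$. Cover the spectrum of all $H_R$ by finitely many intervals
$I=[E_0-1,E_0+1]$, and fix one of them.

Choose at least $n/4-C$ disjoint blocks of four consecutive vertices on the ray. The \emph{barrier} of a block consists of the
$2m$ vertices over its two middle vertices. Call the block good if $|\lambda V-E_0|>4mD+1$ on its barrier. Blocks are good
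independently, each with probability at least $1-2m/q$. For the $j$-th good block, let the cut consist of the $m$ edges
between the two middle fibres. Let $U_j$ be the set of vertices outside the barrier that are adjacent to it. These sets have at
most $d$ elements. They are disjoint from each other and from all barriers.

If $\psi$ has eigenvalue in $I$, the eigenvalue equation bounds $|\psi|$ on the barrier by $(4m)^{-1}\max_{U_j}|\psi|$. Hence (G1) holds with
$\beta=\frac12$.

To define the loads, let $\Phi$ be the quantile function of $\lambda V(x)$. At a control vertex write
\[
\lambda V(u)=\Phi\big((\alpha_u-\omega_u)/q\big),
\]
with $\alpha_u$ uniform on $\{1,\dots,q\}$ and $\omega_u$ independent and uniform on $(0,1)$. For $0<t<t'<1$ the interval $[\Phi(t),\Phi(t')]$ has
probability at least $t'-t$. So, given $\omega_u$, the $q$ possible values differ pairwise by more than $1>3\beta^2$. This is (G2).

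Condition on everything except the $\alpha_u$ and apply Proposition~\ref{prop-count}, with $N$ the number of good blocks. By
\eqref{eq-q}, the probability of a $\tau$-link with eigenvalue in $I$ is at most
\[
C\tau^{-4m}\,\E\,\vartheta^N\leq Ce^{24m\gamma n}(\vartheta+2m/q)^{n/4}\leq Ce^{-2\gamma n}.
\]
There are at most $me^{\gamma n}$ vertices $x$, so \eqref{eq-link} follows. This completes the proof of Theorem~\ref{main2}. \qed

\section{Proof of the main Theorems}\label{sec-proofs}

Passing from the absence of double resonances to dynamical localization is a familiar step, cf.\ \cite{GD}. We need a
version for exponential volume growth. Let $Q_R$ be the correlator of $H_R$, extended by zero beyond generation $R$.

\begin{prop}\label{prop-Q}
Assume \eqref{eq-vol} and \eqref{eq-link}. For every $R\geq|v|$ there is a random integer $r^R$ such that
$\PP(r^R>n)\leq Ce^{-\gamma n}$, with $C$ independent of $R$, and
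\[
\sum_{|x|\geq n}Q_R(v,x)\leq e^{-\gamma n}\qquad\text{for all } n>r^R.
\]
\end{prop}

\begin{proof}
Let $B_n=\{x:|x|\leq n,\ v\leftrightarrow x\}$ and $\tau_n=e^{-6\gamma n}$. Fix a large constant $r_0>|v|$, depending on $\gamma$. Let $r=r^R$ be the least
integer $\geq r_0$ such that, for all $n\geq r$, we have $|B_n|\leq e^{2\gamma n}$ and no vertex of generation $n$ is $\tau_n$-linked to $v$.
The tail bound follows from \eqref{eq-vol}, \eqref{eq-link} and Markov's inequality.

By Lemma~\ref{lem-basis}, $H_R$ has an orthonormal basis of indecomposable eigenvectors. We consider only those $\psi$
with $\psi(v)\neq0$. They are supported in the cluster of $v$, and $Q_R(v,x)\leq\sum_\psi|\psi(v)\psi(x)|$.

Let $k(\psi)$ be the largest $k\geq r$ such that $|\psi(y)|\geq\tau_k$ for some $y$ in generation $k$. Put $k(\psi)=r$ if there is no such $k$.
If $r_0$ is large, the squared norm of $\psi$ outside $B_{k(\psi)}$ is at most $\sum_{j>r}e^{2\gamma j}\tau_j^2\leq\frac12$. By Bessel's inequality, at most
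$2|B_k|\leq2e^{2\gamma k}$ basis vectors have $k(\psi)=k$.

Let $|x|=n>r$ and $k=k(\psi)$. If $k<n$, then $|\psi(x)|<\tau_n$. If $k\geq n$, then $|\psi(v)|<\tau_k$, since otherwise $v$ would be linked to a
vertex of generation $k$. Therefore
\[
Q_R(v,x)\leq\sum_{k\geq r}2e^{2\gamma k}e^{-6\gamma\max\{k,n\}}\leq C_\gamma e^{-4\gamma n}.
\]
Summing over the cluster of $v$ gives $\sum_{|x|\geq n}Q_R(v,x)\leq C'_\gamma e^{-2\gamma n}$. This is at most $e^{-\gamma n}$ if $r_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main-A}, \ref{main-B} and \ref{main-C}]
The finitely supported functions form a core for $H$, so $H_R\oplus0$ converges to $H$ in the strong resolvent sense. The
correlator is the total variation of a spectral measure. It is therefore lower semicontinuous, and
$Q(v,x)\leq\liminf_RQ_R(v,x)$. Put $r_v=1+\liminf_Rr^R$. By Fatou's lemma, $r_v$ has an exponential tail with rate $\gamma$.
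Along a subsequence with $r^R=r_v-1$, Proposition~\ref{prop-Q} gives \eqref{eq-loc}. There are countably many vertices,
so $H$ is localized with rate $\gamma$.

We check the consequences stated after Definition~\ref{def-loc}. By \eqref{eq-loc},
\[
\sup_t\sum_{|x|\geq n}\big|\langle x|e^{-itH}|v\rangle\big|^2\leq e^{-2\gamma n}\qquad\text{for } n\geq r_v.
\]
Each generation is finite, so the orbit of $|v\rangle$ is precompact. By the RAGE theorem, $|v\rangle$ lies in the closed span of the
eigenvectors. Hence the spectrum is pure point. If $\Pi$ is an eigenprojection, then $|\langle x|\Pi|v\rangle|\leq Q(v,x)$. The Gram--Schmidt
procedure applied to the vectors $\Pi|v\rangle$ gives an exponentially decaying orthonormal eigenbasis.

This proves $p_q>p_c$. For the Poisson law with $1\leq c\leq2$ we have $\pi_0,\pi_1,\pi_2\geq e^{-2}$, so $c_q>1$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ER}]
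Take $\ve$ and $\gamma$ from Theorem~\ref{main-A} with $\sigma=e^{-2}$. Let $1<c\leq1+\ve$ satisfy $\gamma/(4\log c)>a+\frac12$, and put
$R=\lfloor\log M/(4\log c)\rfloor$. The first $R$ generations of the Poisson tree have expected size $O(M^{1/4})$. A breadth-first
exploration of $k$ vertices of $G(M,c/M)$ can be coupled to that of the tree with error probability $O(k^2/M)$. This bound
covers both the Poisson approximation and the occurrence of a cycle. So, with probability tending to one, the subgraph induced on the
$R$-ball around $o$ is the truncated tree, and $r^R<R$.

On this event let $\phi_t=e^{-itH_R}|o\rangle$. Only edges leaving generation $R$ contribute to $(A-H_R)\phi_t$. By Proposition~\ref{prop-Q},
\[
\|(A-H_R)\phi_t\|\leq\sqrt M\sum_{|x|=R}|\phi_t(x)|\leq\sqrt M\,e^{-\gamma R}.
\]
Duhamel's formula gives $\|e^{-itA}|o\rangle-\phi_t\|\leq M^{a+1/2}e^{-\gamma R}$ for $|t|\leq M^a$, and this tends to zero. By
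Proposition~\ref{prop-Q} again, the expected supremum over $t$ of $\sum_{|x|\geq n}|\phi_t(x)|^2$ is at most
$e^{-2\gamma n}+\PP(r^R\geq n)\leq Ce^{-\gamma n}$.
\end{proof}

\appendix

\section{Indecomposable eigenvectors and self-adjointness}

\begin{lemma}\label{lem-basis}
Every real symmetric matrix has an orthonormal basis of indecomposable eigenvectors.
\end{lemma}

\begin{proof}
Number the coordinates $x_1,x_2,\dots$ and fix an eigenspace. Let $\Vv_j$ be the subspace of its real vectors that vanish at
$x_1,\dots,x_{j-1}$. Let $\psi_j$ be the orthogonal projection of $|x_j\rangle$ on $\Vv_j$. It spans $\Vv_j\ominus\Vv_{j+1}$, so the
non-zero $\psi_j$ form an orthogonal basis of the eigenspace.

Suppose $\psi_j=\phi+\phi'$ for eigenvectors with disjoint supports. Then both lie in $\Vv_j$, and one of them, say $\phi$,
vanishes at $x_j$. Hence $\|\phi\|^2=\langle\phi,\psi_j\rangle=\phi(x_j)=0$, a contradiction.
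\end{proof}

The next fact is well known, cf.\ \cite{BLS}.

\begin{lemma}\label{lem-sa}
In model {\rm (A)}, $H$ is almost surely essentially self-adjoint on the finitely supported functions.
\end{lemma}

\begin{proof}
Choose $D$ with $\sum_{k>D}k\pi_k<1$. Consider the edges from vertices with more than $D$ children to these children. They form
subcritical Galton--Watson trees, which are almost surely all finite. The remaining edges form a graph of degree at
most $D+1$. So $H$ is a bounded perturbation of a direct sum of finite symmetric matrices.
\end{proof}

\end{document}
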